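# Extension complexity of polytopes in fixed dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X_d(n)$ be the largest extension complexity of a polytope of dimension at most $d$ with at most $n$ vertices. We prove that, for every fixed $d$ and all large $n$,
$$n^{1-C/\sqrt d}\le X_d(n)\le n^{1-c_d},$$
where $C$ is absolute and $c_d>0$. The lower bound disproves the conjecture of Kwan, Sauermann and Zhao that $X_d(n)=O_d(\sqrt n)$. The upper bound extends Shitov's power saving for polygons to every dimension. We also show that linear programs approximating the $3\times3$ positive semidefinite cone to accuracy $\delta$ need size $\delta^{-\Omega(1)}$.

## 1. Introduction

The *extension complexity* $\operatorname{xc}(P)$ of a polytope $P$ is the least number of facets of a polytope that projects onto $P$. It is at most the number $n$ of vertices. How much can this bound be improved when the dimension is fixed?

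**Previous results.** Fiorini, Rothvoß and Tiwary [FRT] proved $X_2(n)\ge\sqrt{2n}$. Padrol [Pa] proved lower bounds of order $\sqrt n$ for generic polytopes of any fixed dimension. Shitov [S] proved $X_2(n)\le147n^{2/3}$.

Kwan, Sauermann and Zhao [KSZ] showed that random polytopes of fixed dimension have extension complexity $\Theta(\sqrt n)$. They put forward the conjecture, which they called ambitious, that $X_d(n)=O(\sqrt n)$ for every fixed $d$. They also constructed polytopes of extension complexity $n^{1-o(1)}$, but in growing dimension $n^{o(1)}$. Recently the order $\sqrt n$ was established for the *virtual* extension complexity of polygons [BHKL].

To our knowledge, no lower bound $\omega(\sqrt n)$ was known in any fixed dimension, and no upper bound $o(n)$ was known for any $d\ge3$. We determine the qualitative answer: a power saving always exists, but it tends to zero as the dimension grows.

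**Theorem 1.** There is an absolute constant $C$, and for each $d\ge2$ a constant $c_d>0$, such that for all $n\ge n_0(d)$,
$$n^{1-C/\sqrt d}\le X_d(n)\le n^{1-c_d}.$$

Both bounds come from results on the nonnegative rank $\operatorname{rank}_+M$, the least number of nonnegative rank-one matrices with sum $M$.

**Theorem 2.** There are absolute constants $c,C>0$ such that for all $k\ge1$ and $n\ge2$ there is an $n\times n$ integer matrix of rank at most $k+2$ whose entrywise square $M$ satisfies
$$\operatorname{rank}_+M\ge \frac{c\,n^{1-C/k}}{(k+\log n)^7}.$$

Here $\operatorname{rank}M\le\binom{k+3}2$. Taking $k=\lceil\log n\rceil$ gives $\operatorname{rank}_+M/\operatorname{rank}M=\Omega(n/\log^9n)$. This improves the ratio $n^{1-O(\log\log n/\sqrt{\log n})}$ of [KSZ].

**Theorem 3.** For every $D\ge2$ there is $c>0$ such that every nonnegative matrix with $n$ rows and rank at most $D$ has nonnegative rank $O_D(n^{1-c})$.

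Our last result concerns the set $\mathcal D_m$ of real positive semidefinite $m\times m$ matrices of trace one. The disc $\mathcal D_2$ has $\delta$-approximations of extension complexity $O(\log(1/\delta))$, by Ben-Tal and Nemirovski [BN]. The lower bounds of [BFPS, F] address the regime $m\to\infty$. We show that logarithmic dependence on the accuracy already fails for $m=3$.

**Theorem 4.** There is an absolute $c>0$ such that the following holds for $m\ge3$ and $0<\delta\le\delta_0(m)$. Every polytope $P$ with $\mathcal D_m\subseteq P\subseteq\{X:X\succeq-\delta I\}$ has $\operatorname{xc}(P)\ge\delta^{-cm}$.

**Methods and credit.** The lower bounds start from the idea used by Bhore, Browne and Zheng [BBZ] for weak $\varepsilon$-nets. They apply the quadratic lift to an Elekes-type grid with many point–hyperplane incidences. The squared equation of each hyperplane then becomes a nonnegative affine function on the convex hull of the lifted points. We use these squares as slack functions.

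We restrict the digits of the grid coordinates and prove a corruption inequality in the style of Razborov [Ra] and [BFPS]. Its proof conditions on a prefix of one input and a suffix of the other, as in direct-sum arguments [BBCR]. Random sampling, analysed by Maurey's empirical method, then reduces the number of points. We finish with the hyperplane separation bound (see [Ro]).

The upper bound shares rank-one terms between distant parts of the polytope, as in [S, KSZ]. It also uses a Ramsey-type theorem of Pór [Po].

We need two standard facts [Y].

* **(F1)** $\operatorname{xc}(P)$ is the nonnegative rank of the vertex–facet slack matrix of $P$, which has rank $\dim P+1$.
* **(F2)** If $v_i\in P$ and the $h_j$ are affine functions nonnegative on $P$, then $\operatorname{rank}_+(h_j(v_i))_{i,j}\le\operatorname{xc}(P)+1$.

In Sections 2 and 3, implied constants are absolute and expectations are uniform unless stated otherwise.

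## 2. The lifted grid

### 2.1 Construction

Fix $B=10^5$, $\varepsilon=10^{-6}$ and $c_0=\varepsilon^2/8$. For integers $k,\ell\ge1$ put
$$N=k\ell,\qquad U=B^\ell,\qquad \rho=3B^{\ell-1},\qquad T=kU^2.$$
For $\xi,\eta\in\{0,1\}^N$ define $x(\xi),a(\eta)\in\mathbb Z^k$ by
$$x(\xi)_r=\sum_{i=1}^{\ell}\xi_{(r-1)\ell+i}B^{\ell-i},\qquad a(\eta)_r=\sum_{i=1}^{\ell}\eta_{(r-1)\ell+i}B^{i}.$$
Write $\langle\eta,\xi\rangle=a(\eta)\cdot x(\xi)$. This bilinear form takes values in $[0,T]$. Subscripts such as $\xi_{<j}$ mean that all other entries are set to zero.

For every $j\in[N]$,
$$\langle\eta_{\le j},\xi_{\ge j}\rangle=U\eta_j\xi_j+e,\qquad 0\le e\le\rho. \tag{1}$$
Indeed, only the coordinate $r$ containing position $j$ contributes. In that coordinate, $\eta_{j-u}\xi_{j+v}$ has coefficient $UB^{-u-v}$. Hence $e\le U((1-1/B)^{-2}-1)\le\rho$.

Let
$$\mathcal P=\{0,1\}^N\times\{1,\dots,T\},\qquad \mathcal Y=\{0,1\}^N\times\{-2T+1,\dots,2T\}.$$
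We view $p=(\xi,t)\in\mathcal P$ as the grid point $(x(\xi),t)$, and $y=(\eta,b)\in\mathcal Y$ as the hyperplane $t=a(\eta)\cdot x+b$. Put
$$z=z(p,y)=t-b-\langle\eta,\xi\rangle .$$
Then $z=u_p\cdot v_y$, where $u_p=(x(\xi),t,1)$ and $v_y=(-a(\eta),1,-b)$ lie in $\mathbb Z^{k+2}$. So $z^2=v_y^{\mathsf T}(u_pu_p^{\mathsf T})v_y$ is a linear function of the quadratic lift $u_pu_p^{\mathsf T}$.

The quantities $|z|$, $\|u_p\|$ and $\|v_y\|$ are at most $3T$. By the choice of the range of $b$,
$$\Pr_y[z(p,y)=z_0]=\frac1{4T}\qquad\text{for every } p \text{ and every integer } |z_0|\le T. \tag{2}$$

### 2.2 A corruption inequality

For a function $F$ on $\{0,1\}^N$ let
$$\Delta_jF(\xi_{<j})=\bigl|\,\mathbb E[F\mid \xi_{<j},\xi_j=0]-\mathbb E[F\mid \xi_{<j},\xi_j=1]\,\bigr|.$$

**Lemma 5.** If $0\le F\le H$, then $\frac1N\sum_j\mathbb E\Delta_jF\le\varepsilon\,\mathbb EF+2He^{-c_0N}$.

*Proof.* We always have $\mathbb E\Delta_jF\le2\mathbb EF$, so assume $\mathbb EF>He^{-c_0N}$. Let $\nu$ be the probability measure with density $F/\mathbb EF$. Its relative entropy with respect to the uniform measure is at most $c_0N$.

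Let $d_j$ be the $\ell_1$-distance between the $\nu$-law of $\xi_j$ given $\xi_{<j}$ and a uniform bit. Then $\mathbb E\Delta_jF=2\,\mathbb EF\cdot\mathbb E_\nu d_j$. Pinsker's inequality and the chain rule give $\sum_j\mathbb E_\nu d_j^2\le2c_0N$. By Cauchy–Schwarz, $\frac1N\sum_j\mathbb E_\nu d_j\le\sqrt{2c_0}=\varepsilon/2$. ∎

Define two functions on $\mathcal P\times\mathcal Y$:
$$W^+=\mathbf 1[|z-U|\le\rho],\qquad W^-=68\cdot\mathbf 1[|z|\le17\rho]+20\varepsilon\cdot\mathbf 1[|z-U|\le5\rho].$$
Roughly, the next lemma says that a large rectangle containing many pairs with $z\approx U$ also contains many with $z\approx0$.

**Lemma 6.** Let $f:\mathcal P\to\mathbb R_{\ge0}$ and $g:\mathcal Y\to\mathbb R_{\ge0}$ satisfy $f(p)g(y)\le1$ whenever $|z-U|\le5\rho$. Then
$$\mathbb E[(W^+-W^-)fg]\le O\bigl((\rho/T)e^{-c_0N}\bigr).$$

*Proof.* For a function or event $w$ on $\mathcal P\times\mathcal Y$, write
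$$\Phi(w)=\mathbb E_{\xi,\eta}\sum_{t,b}wfg=4T^2\,\mathbb E[wfg].$$
Fix $j\in[N]$, let $\sigma=(\xi_{<j},\eta_{>j})$, and put
$$t'=t-\langle\eta_{>j},\xi_{\ge j}\rangle,\qquad b'=b+\langle\eta,\xi_{<j}\rangle+U.$$
Given $\sigma$, the integer $t'$ depends only on $p$, and $b'$ depends only on $y$. By (1),
$$z=t'-b'+U(1-\xi_j\eta_j)-e,\qquad 0\le e\le\rho. \tag{3}$$

Set $w_0=2\rho$ and $w_1=8\rho$. For $s\in\mathbb Z$ and $u\in\{0,1\}$ define functions of $(\sigma,s)$ by
$$\alpha_u=\mathbb E\Bigl[\sum_{t:\,|t'-s|\le w_u}f(\xi,t)\Bigm|\sigma,\ \xi_j=u\Bigr],\qquad
\beta_u=\mathbb E\Bigl[\sum_{b:\,|b'-s|\le w_u}g(\eta,b)\Bigm|\sigma,\ \eta_j=u\Bigr].$$
Any four nonnegative numbers satisfy
$$\alpha_0\beta_0\le\alpha_1\beta_1+(\alpha_0-\alpha_1)_+\beta_0+\alpha_0(\beta_0-\beta_1)_+ . \tag{4}$$
We apply $\mathbb E_\sigma\sum_s$ to each term and then average over $j$.

*The left side.* Suppose $\xi_j=\eta_j=0$ and $|z-U|\le\rho$. Then $|t'-b'|\le2\rho$ by (3), so at least $2\rho$ integers $s$ are within $w_0$ of both $t'$ and $b'$. Since $\Pr[\xi_j=\eta_j=0]=1/4$,
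$$\mathbb E_\sigma\sum_s\alpha_0\beta_0\ge8\rho\,\Phi\bigl(W^+\mathbf 1[\xi_j=\eta_j=0]\bigr).$$
By Hoeffding's inequality, at least $N/8$ indices have $\xi_j=\eta_j=0$, except with probability at most $e^{-N/32}$. For fixed $\xi,\eta$ we have $\sum_{t,b}W^+fg\le3\rho T$. So the average over $j$ is at least
$$\rho\,\Phi(W^+)-3\rho^2Te^{-N/32}.$$

*The first term on the right.* A pair counted by $\alpha_1\beta_1$ has $\xi_j=\eta_j=1$ and $|t'-b'|\le16\rho$. Hence $|z|\le17\rho$. The pair is counted for at most $17\rho$ values of $s$, so
$$\mathbb E_\sigma\sum_s\alpha_1\beta_1\le68\rho\,\Phi(|z|\le17\rho).$$

*The second term.* For $y=(\eta,b)$ define
$$F_y(\xi)=g(y)\sum_{t:\,|z-U|\le5\rho}f(\xi,t).$$
This function does not depend on $j$, and $0\le F_y\le11\rho$. Suppose that $y$ agrees with $\sigma$, that $\eta_j=0$, and that $|b'-s|\le2\rho$. For either value of $\xi_j$, (3) gives
$$|t'-s|\le2\rho\ \Longrightarrow\ |z-U|\le5\rho\ \Longrightarrow\ |t'-s|\le8\rho .$$
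Therefore $g(y)(\alpha_0-\alpha_1)_+\le\Delta_jF_y(\xi_{<j})$.

Now expand $\beta_0$. Each $y$ occurs for at most $5\rho$ values of $s$, and dropping the condition $\eta_j=0$ costs a factor $2$. Thus
$$\mathbb E_\sigma\sum_s(\alpha_0-\alpha_1)_+\beta_0\le10\rho\,\mathbb E_\eta\sum_b\mathbb E_\xi\Delta_jF_y .$$
By Lemma 5, the average over $j$ is at most
$$10\rho\varepsilon\,\Phi(|z-U|\le5\rho)+O(\rho^2Te^{-c_0N}).$$

*The third term* has the same bound. Exchange the roles of $p$ and $y$, use the functions $\eta\mapsto f(p)\sum_{b:\,|z-U|\le5\rho}g(\eta,b)$, and apply Lemma 5 with the bits in reverse order.

Substituting these estimates in (4) gives $\Phi(W^+)\le\Phi(W^-)+O(\rho Te^{-c_0N})$. Divide by $4T^2$. ∎

Put $W=W^+-256W^-$. Let $M'$ be any matrix on $\mathcal P\times\mathcal Y$ with $|M'-z^2|\le\rho^2$ entrywise. By (2), for every $p$,
$$\mathbb E_y[WM']\ge\frac1{4T}\Bigl(2\rho\cdot\frac{U^2}2-256\bigl(68\cdot35\rho\cdot290\rho^2+20\varepsilon\cdot11\rho\cdot2U^2\bigr)\Bigr)\ge\frac{\rho U^2}{8T}. \tag{5}$$
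The last step holds because the two subtracted terms are less than $0.16\rho U^2$ and $0.12\rho U^2$.

### 2.3 Proof of Theorem 4

Let $k=m-2$, and let $\ell$ be largest with $(3T)^4\le1/\delta$. For small $\delta$ we have $\ell=\Omega(\log(1/\delta))$.

The points $u_pu_p^{\mathsf T}/\|u_p\|^2$ lie in $P$. The functions $X\mapsto v_y^{\mathsf T}Xv_y+\delta\|v_y\|^2$ are nonnegative on $P$. By (F2) and rescaling of rows, the matrix
$$M'=z^2+\delta\|u_p\|^2\|v_y\|^2$$
is a sum of $r\le\operatorname{xc}(P)+1$ nonnegative rank-one matrices.

We have $|M'-z^2|\le1$, so each summand is at most $2U^2$ wherever $|z-U|\le5\rho$. Since $W\le W^+-W^-$, Lemma 6 and (5) give
$$\frac{\rho U^2}{8T}\le r\cdot2U^2\cdot O\bigl((\rho/T)e^{-c_0k\ell}\bigr).$$
Hence $r=\Omega(e^{c_0k\ell})$, which proves the theorem. ∎

## 3. Sampling and the lower bound

Lemma 6 gives a lower bound that is only a small power of $|\mathcal P|$. We now discard most of the points while keeping most of the bound.

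For a real matrix $V$, let $\|V\|_+=\max\mathbb E[Vfg]$, where $f$ and $g$ range over $[0,1]$-valued functions on the rows and columns. Equivalently,
$$\|V\|_+=\max_{G}\ \mathbb E_p\bigl(\mathbb E_y[V(p,y)\mathbf 1_G(y)]\bigr)_+,$$
where $G$ ranges over sets of columns. The next lemma has a sampling error close to $1/n$, rather than $1/\sqrt n$, at the price of a constant factor on the negative part.

**Lemma 7.** Let $\mathcal P,\mathcal Y$ be any finite sets and let $V^\pm:\mathcal P\times\mathcal Y\to[0,1]$. Put $\delta=\|V^+-V^-\|_+$. Suppose $n\ge2$, $L\ge1$ and $|\mathcal P|,|\mathcal Y|,n\le e^L$. Sample $n$ rows independently and uniformly. With probability at least $0.9$, the sampled matrices satisfy
$$\|V^+-16V^-\|_+=O(L\delta+L^3/n).$$

*Proof.* For $G\subseteq\mathcal Y$ put $u^\pm(p)=\mathbb E_y[V^\pm(p,y)\mathbf 1_G(y)]$. Let $\Gamma=\{2^{-i}:1\le i\le\lceil\log_2n\rceil\}$, so that $|\Gamma|\le3L$. For $\gamma\in\Gamma$ let
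$$S_\gamma(G)=\{p:\ u^+(p)\ge\gamma,\ u^-(p)\le\gamma/8\}.$$
If $u^+>1/n$, there is $\gamma\in\Gamma$ with $\gamma<u^+\le2\gamma$. It follows that
$$(u^+-16u^-)_+\le\frac1n+\sum_{\gamma\in\Gamma}2\gamma\,\mathbf 1_{S_\gamma(G)}. \tag{6}$$

We cover the sets $S_\gamma(G)$ by a small family of sparse sets. Fix $G$ and $\gamma$, and let $m=\lceil1000L/\gamma\rceil$. Draw $y_1,\dots,y_m$ independently and uniformly, and put
$$\hat u^\pm(p)=\frac1m\sum_iV^\pm(p,y_i)\mathbf 1_G(y_i).$$
By Bernstein's inequality, each estimate
$$|\hat u^\pm(p)-u^\pm(p)|\le\tfrac18\max(u^\pm(p),\gamma)$$
fails with probability at most $2e^{-m\gamma/192}\le2e^{-5L}$. So some choice of the $y_i$ satisfies all $2|\mathcal P|$ estimates. For that choice define
$$Q=\{p:\ \hat u^+(p)\ge7\gamma/8,\ \hat u^-(p)\le\gamma/4\}.$$
Then $S_\gamma(G)\subseteq Q$. On $Q$ we have $u^+\ge3\gamma/4$ and $u^-\le3\gamma/8$. Since $\mathbb E(u^+-u^-)_+\le\delta$, the density of $Q$ in $\mathcal P$ is at most $3\delta/\gamma$.

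The set $Q$ is determined by the sequence $(y_i)$ with the entries outside $G$ replaced by blanks. So, as $G$ varies, at most $(|\mathcal Y|+1)^m\le e^{2Lm}$ sets $Q$ occur.

For each such $Q$, the number $Z$ of sampled rows in $Q$ satisfies $\mathbb Ee^Z\le e^{6n\delta/\gamma}$. By Markov's inequality and a union bound, with probability at least $1-3Le^{-5L}\ge0.9$,
$$Z\le6n\delta/\gamma+2Lm+5L=O\bigl((n\delta+L^2)/\gamma\bigr)$$
for all $\gamma$ and all $Q$ simultaneously. Now average (6) over the sampled rows. ∎

**Proof of Theorem 2.** Use the construction of Section 2 with $\ell=\lceil(\ln n)/(c_0k)\rceil$. Then $e^{-c_0N}\le1/n$ and $U\le Bn^{O(1/k)}$, and we may take $L=O(k+\log n)$. It suffices to find a matrix of the required form with
$$\operatorname{rank}_+M=\Omega\bigl(n/(k^3U^3L^4)\bigr). \tag{7}$$
We may assume that $n$ exceeds a large constant times $(kU)^2$. Otherwise the all-ones matrix satisfies (7).

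Lemma 6 gives $\|W^+-W^-\|_+=O(1/n)$. By scaling, Lemma 7 applies to matrices bounded by an absolute constant. Use it to fix rows $p_1,\dots,p_n$ on which $\|W^+-16W^-\|_+=O(L^3/n)$.

Apply Lemma 7 again, this time to the transposes of $W^+$ and $16W^-$, sampling columns $y_1,\dots,y_n$. With probability at least $0.9$, the resulting $n\times n$ matrix satisfies
$$\|W\|_+=O(L^4/n). \tag{8}$$

Let $M_{ij}=z(p_i,y_j)^2$. The $n$ column averages $\frac1n\sum_iW(p_i,y_j)M_{ij}$ are independent. They have absolute value $O(U^2)$, because $W$ vanishes when $|z|>2U$. By (5), their mean is at least $\rho U^2/(8T)=\Omega(U/k)$. By Chebyshev's inequality and our assumption on $n$, with probability at least $0.9$,
$$\mathbb E_{i,j}[WM]=\Omega(U/k). \tag{9}$$

Fix columns satisfying (8) and (9). If $M$ is a sum of $r$ nonnegative rank-one matrices, each has entries at most $9T^2$. Each is therefore of the form $9T^2fg$ with $f,g$ taking values in $[0,1]$. Hence
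$$\Omega(U/k)\le r\cdot9T^2\cdot O(L^4/n).$$
Since $T=kU^2$, this is (7). ∎

**Proof of the lower bound in Theorem 1.** For $d\le4$ the bound is trivial once $C\ge2$. Otherwise let $k$ be largest with $\binom{k+3}2-1\le d$, so that $k=\Omega(\sqrt d)$. If $k$ is below a suitable absolute constant, the bound is again trivial after increasing $C$. For larger $k$ and large $n$, the matrix $M$ above is the sampled one.

Let $P=\operatorname{conv}\{u_{p_i}u_{p_i}^{\mathsf T}:i\in[n]\}$. These symmetric matrices have last diagonal entry $1$, so $\dim P\le d$. The functions $X\mapsto v_{y_j}^{\mathsf T}Xv_{y_j}$ are nonnegative on $P$ and take the values $M_{ij}$. By (F2), $\operatorname{xc}(P)\ge\operatorname{rank}_+M-1$. For large $n$, the logarithmic factors are absorbed by increasing $C$. ∎

## 4. The upper bound

The notation in this section is independent of Sections 2 and 3. Implied constants may depend on $D$.

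For a finite set $S\subset\mathbb R^D$, let $\operatorname{gen}(S)$ be the least size of a family of nonnegative functions on $S$ with the following property: every linear functional that is nonnegative on $S$ agrees on $S$ with a nonnegative combination of the family. Clearly $\operatorname{gen}(S)\le|S|$, and $\operatorname{gen}$ is subadditive over disjoint unions.

A set is in *general position* if any $D$ of its vectors are linearly independent.

**Proposition 8.** There is $c=c(D)>0$ such that every set of $n\ge n_0(D)$ vectors in general position has a nonempty subset $S$ with $\operatorname{gen}(S)=O(|S|n^{-c})$.

**Proof of Theorem 3 and the upper bound in Theorem 1.** Given $n$ vectors in general position, repeatedly remove subsets given by Proposition 8 until fewer than $\sqrt n$ vectors remain. By subadditivity, the whole set has $\operatorname{gen}=O(n^{1-c/2}+\sqrt n)$.

Now let $M$ be nonnegative of rank at most $D$, with zero columns deleted. Write $M_{ij}=y_j(p_i)$ with $p_i\in\mathbb R^D$ and $y_j$ linear. Adding a small positive multiple of $\sum_ip_i$ to every $p_i$ makes all entries positive. A further small perturbation puts the $p_i$ in general position. So $M$ is a limit of matrices of nonnegative rank $O(n^{1-c/2}+\sqrt n)$.

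The rank-one summands stay bounded, so by compactness $M$ satisfies the same bound. This proves Theorem 3. The upper bound in Theorem 1 follows from (F1). ∎

It remains to prove Proposition 8.

### 4.1 Splitting a set of vectors

Let $\beta_1,\dots,\beta_D$ be a basis of linear functionals. Write $p\prec p'$ if no $\beta_l$ vanishes at $p$ or $p'$, and
$$\left|\frac{\beta_{l+1}(p')}{\beta_l(p')}\right|\ge5\left|\frac{\beta_{l+1}(p)}{\beta_l(p)}\right|\qquad(1\le l<D).$$
This is a strict partial order. The next lemma is a version of Pór's theorem [Po]. We include a proof because we need the basis to be determined by boundedly many of the vectors.

**Lemma 9.** For every $J$ there is $N_0$ such that any $N_0$ vectors in general position include distinct vectors $e_1,\dots,e_{D-1},p_1,\dots,p_J,e'_1,\dots,e'_{D-1}$ with $p_1\prec\dots\prec p_J$ for the basis
$$\beta_l(p)=\det(e_1,\dots,e_{l-1},p,e'_l,\dots,e'_{D-1})\qquad(1\le l\le D).$$

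*Proof.* These functionals form a basis by triangularity: $\beta_l(e_i)=0$ for $i<l$, $\beta_l(e_l)\ne0$ for $l<D$, and $\beta_D\neq0$.

Order the vectors arbitrarily. Given an increasing $(D+2)$-tuple and $l\in[D-1]$, let $v_1,\dots,v_4$ be its entries in positions $l,\dots,l+3$. Let $[u,v]$ be the determinant obtained by replacing these four entries with $u,v$. Put
$$\chi_l=\left|\frac{[v_1,v_3][v_2,v_4]}{[v_1,v_2][v_3,v_4]}\right|.$$
By Ramsey's theorem, we may pass to a long subsequence with two properties. All increasing $D$-tuples have determinants of the same sign. For each $l$, the inequality $\chi_l\ge5$ holds either for all tuples or for none.

We show that it holds for some tuple. Fix the first $l-1$ and the last $D-1-l$ vectors of the subsequence. Call the others $u_0,u_1,\dots,u_m,u_\infty$, where $m\ge12$. Put $\tau_i=[u_0,u_i]/[u_i,u_\infty]$. The Plücker relation gives
$$\tau_j-\tau_i=\frac{[u_0,u_\infty][u_i,u_j]}{[u_i,u_\infty][u_j,u_\infty]}>0\qquad(1\le i<j\le m).$$
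So for indices $i_1<i_2<i_3<i_4$,
$$\chi_l=\frac{\tau_{i_3}-\tau_{i_1}}{\tau_{i_2}-\tau_{i_1}}\cdot\frac{\tau_{i_4}-\tau_{i_2}}{\tau_{i_4}-\tau_{i_3}}.$$
Both factors exceed $1$. The shortest gap between consecutive $\tau_i$ has at least five further $\tau_i$ on one side. Using that gap as a denominator, we can make one factor at least $5$.

Thus $\chi_l\ge5$ for all tuples and all $l$. Choose the required vectors in order from the subsequence. For the tuple $(e_1,\dots,e_l,p_i,p_{i+1},e'_l,\dots,e'_{D-1})$, the inequality $\chi_l\ge5$ is the $l$-th condition in $p_i\prec p_{i+1}$. ∎

**Lemma 10.** For every $K$ there is $\kappa\in(0,1)$ with the following property. For every set $V$ of at least $1/\kappa$ vectors in general position, there are a basis, vectors $\theta_0,\dots,\theta_K$, and disjoint sets $V_1,\dots,V_K\subseteq V$ such that
$$|V_r|\ge\kappa|V|,\qquad \theta_{r-1}\prec p\prec\theta_r\quad\text{for all }p\in V_r.$$

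*Proof.* Use Lemma 9 with $J=2K+1$. Let $w=J+2D-2$ and $\kappa=N_0^{-w}$. By double counting, $V$ contains at least $\binom{|V|}w/\binom{N_0}w\ge\kappa|V|^w$ ordered tuples as in that lemma.

Fix all entries except $p_2,p_4,\dots,p_{2K}$ so that at least $\kappa|V|^K$ tuples remain. This fixes the basis. Put $\theta_r=p_{2r+1}$ and $V_r=\{p\in V:\theta_{r-1}\prec p\prec\theta_r\}$. Then $\prod_r|V_r|\ge\kappa|V|^K$, so every $|V_r|\ge\kappa|V|$. ∎

### 4.2 The tree and its critical leaves

Choose an even integer $u$ so large that $K=2^u$ satisfies
$$2D^4(2u+1)^D\le K^{1/4}. \tag{10}$$
Take $\kappa$ from Lemma 10, and put
$$h=\left\lfloor\frac{\log n}{\log(K^{2D}/\kappa)}\right\rfloor,\qquad m=K^{2Dh}\le\kappa^hn .$$
Apply Lemma 10 recursively to the $n$ given vectors. This yields a $K$-ary tree of subsets of depth $h$. Each internal node has its own basis and its own separators $\theta_r$. Trim each leaf $G$ to exactly $m$ vectors $p_{G,1},\dots,p_{G,m}$. Let $S$ be the union of the leaves, so $|S|=mK^h$.

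At an internal node, expand a functional as $y=\sum_ly_l\beta_l$, and put
$$Y(p)=\max_l|y_l\beta_l(p)|.$$
Then $|y(p)|\le DY(p)$.

In the space of functionals, take all hyperplanes $y_l\beta_l(\theta_r)=\pm y_{l'}\beta_{l'}(\theta_r)$ with $l\ne l'$, over all nodes and separators. Call the closures of the regions of this arrangement *cells*. There are $O(K^h)$ hyperplanes, and their intersection is $\{0\}$. So the cells are pointed cones, and the number of pairs (cell, extreme ray of that cell) is $O(K^{2Dh})=O(m)$.

Fix a cell $\sigma$ and an internal node. For $y$ in the interior of $\sigma$, the maximum defining $Y(\theta_r)$ is attained at a unique index $l_r$, which does not depend on $y$. By continuity, $l_r$ attains the maximum for all $y\in\sigma$. The definition of $\prec$ gives $l_0\le\dots\le l_K$. It also gives, for $p\in V_r$ and $y\in\sigma$,
$$\begin{aligned}|y_l\beta_l(p)|&\le5^{-(l_{r-1}-l)}\,|y_{l_{r-1}}\beta_{l_{r-1}}(p)|&&(l<l_{r-1}),\\
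|y_l\beta_l(p)|&\le5^{-(l-l_r)}\,|y_{l_r}\beta_{l_r}(p)|&&(l>l_r).\end{aligned} \tag{11}$$

Call the child $V_r$ *critical* for $\sigma$ if $l_{r-1}<l_r$, and *regular* otherwise. A node has fewer than $D$ critical children. On a regular child, summing (11) gives
$$|y(p)|\ge Y(p)/2. \tag{12}$$
A *critical leaf* is a leaf whose path from the root uses only critical children. Each cell has at most $D^h$ critical leaves.

### 4.3 Functions shared between leaves

Identify $[K]$ with $\{0,1\}^u$. Let $\mathcal R$ be the family of subcubes obtained by fixing at most $D$ coordinates. Then $|\mathcal R|\le(2u+1)^D$. Given one element of $[K]$ and at most $D$ others, some member of $\mathcal R$ contains the first and avoids the others.

A *label* $\lambda$ assigns to each depth $0,\dots,h-1$ a triple $(a,b,R)$ with $1\le a<b\le D$ and $R\in\mathcal R$. There are at most $(D^2|\mathcal R|)^h$ labels.

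For each label $\lambda$ and each $j\in[m]$, we attach a nonzero nonnegative function to every node, from the leaves up. At a leaf $G$, take the indicator function of $p_{G,j}$.

At an internal node whose depth has the triple $(a,b,R)$, let $f_1,\dots,f_K$ be the functions of its children. Put
$$\tau=|\beta_b/\beta_a|,\qquad A_r=\max_{p\in V_r}\frac{f_r(p)}{|\beta_a(p)|},\qquad B_r=\max_{p\in V_r}\frac{f_r(p)}{|\beta_b(p)|}.$$
Rescale $f_2,\dots,f_K$ successively by positive constants so that
$$A_r=\tau(\theta_r)B_{r+1}\qquad(1\le r<K). \tag{13}$$
Attach $\sum_{r\in R}f_r$ to the node. Let $f_{\lambda,j}$ be the function attached to the root. It is supported on the vectors $p_{G,j}$, as $G$ ranges over the leaves.

On $V_r$ we have $\tau(\theta_{r-1})\le\tau\le\tau(\theta_r)$. Hence $\tau(\theta_{r-1})B_r\le A_r\le\tau(\theta_r)B_r$. Together with (13), this gives
$$A_1\le\dots\le A_K,\qquad B_1\ge\dots\ge B_K. \tag{14}$$

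**Lemma 11.** Let $G$ be a critical leaf for $\sigma$. There is a label $\lambda=\lambda(\sigma,G)$ such that, for every $j$, the function $f=f_{\lambda,j}$ is positive at $p_{G,j}$, vanishes on all other critical leaves, and satisfies
$$\frac{|y(p_{G,j})|}{f(p_{G,j})}\,f(p)\le(2D)^h\,|y(p)|\qquad(y\in\sigma,\ p\in S).$$

*Proof.* At each ancestor of $G$, let $V_r$ be the child containing $G$. For that depth choose $(a,b)=(l_{r-1},l_r)$, and choose $R\in\mathcal R$ containing $r$ and no other critical index. This gives the first two assertions.

Fix $y\in\sigma$. We first prove the following claim at each ancestor of $G$.

> *Claim.* If $\mu\ge0$ and $\mu f_r\le Y$ on $V_r$, then $\mu f_{r'}\le Y$ on $V_{r'}$ for every $r'$.

Let $p\in V_r$. By (11), $Y(p)=|y_l\beta_l(p)|$ for some $l$ with $a\le l\le b$. The index $a$ attains the maximum at $\theta_{r-1}$, and $\theta_{r-1}\prec p$. Therefore
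$$Y(p)=|y_l\beta_l(\theta_{r-1})|\left|\frac{\beta_l(p)}{\beta_l(\theta_{r-1})}\right|\le|y_a\beta_a(\theta_{r-1})|\left|\frac{\beta_b(p)}{\beta_b(\theta_{r-1})}\right|=\frac{|y_a|\,|\beta_b(p)|}{\tau(\theta_{r-1})}.$$
Similarly, $b$ attains the maximum at $\theta_r$, and $p\prec\theta_r$. Therefore
$$Y(p)\le|y_b\beta_b(\theta_r)|\left|\frac{\beta_a(p)}{\beta_a(\theta_r)}\right|=|y_b|\,\tau(\theta_r)\,|\beta_a(p)|.$$
It follows that $\mu\,\tau(\theta_{r-1})B_r\le|y_a|$ and $\mu A_r\le\tau(\theta_r)|y_b|$. By (13) and (14),
$$\mu A_{r'}\le|y_a|\quad(r'<r),\qquad \mu B_{r'}\le|y_b|\quad(r'>r).$$
So on $V_{r'}$ the function $\mu f_{r'}$ is at most $|y_a\beta_a|$ or $|y_b\beta_b|$, respectively. Both are at most $Y$, which proves the claim.

Now induct upwards from $G$. We show that the function attached to the ancestor at height $e$, scaled to equal $|y(p_{G,j})|$ at $p_{G,j}$, is at most $(2D)^e|y|$. This is clear for $e=0$.

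At height $e\ge1$, the scaled function is at most $(2D)^{e-1}|y|\le(2D)^{e-1}DY$ on $V_r$, by induction. By the claim, it is at most $(2D)^{e-1}DY$ on every child. The other children indexed by $R$ are regular, so (12) bounds it there by $(2D)^e|y|$. On the remaining children it is zero. ∎

### 4.4 Proof of Proposition 8

Put $q=K^{h/2}$, which is a power of two. Identify the $K^h$ leaves with the points of the affine plane $\mathbb F_q^2$. Let $s=(2D^2)^h$; by (10), $s\le q$. Let $\mathcal L$ consist of the $sq$ lines in $s$ parallel classes. Every leaf lies on $s$ of these lines, and two leaves share at most one.

For $\Lambda\in\mathcal L$, let $\mathbf 1_\Lambda$ be the indicator of the union of the leaves on $\Lambda$. Our first generators are the functions $f_{\lambda,j}\mathbf 1_\Lambda$. By (10), their number is at most
$$(D^2|\mathcal R|)^h\cdot m\cdot sq\le mK^{3h/4}.$$

Let $\sigma$ be a cell containing a nonzero functional that is nonnegative on $S$. Suppose $p$ lies in a noncritical leaf. Then $p$ lies in a regular child of some node, so (12) gives $y(p)\ne0$ for all $y\in\sigma\setminus\{0\}$. This set is connected. Hence $y(p)\ge0$ for *all* $y\in\sigma$.

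For $y\in\sigma$, define a function on $S$ by
$$E_\sigma(y)=\sum_{G\text{ critical}}\ \sum_{j=1}^m\ \frac1s\sum_{\Lambda\in\mathcal L,\ \Lambda\ni G}\ \frac{y(p_{G,j})}{f_{\lambda(\sigma,G),j}(p_{G,j})}\ f_{\lambda(\sigma,G),j}\,\mathbf 1_\Lambda .$$
It depends linearly on $y$. By Lemma 11, it equals $y$ on every critical leaf.

Now let $p$ lie in a noncritical leaf. Each critical $G$ contributes at $p$ through at most one $j$ and at most one line. So Lemma 11 gives
$$|E_\sigma(y)(p)|\le D^h\cdot\frac1s\cdot(2D)^h\,y(p)=y(p).$$
Thus the remainder $R_\sigma(y)=y|_S-E_\sigma(y)$ is linear in $y$ and is nonnegative for every $y\in\sigma$. It is therefore a nonnegative combination of the nonnegative functions $R_\sigma(y')$, where $y'$ runs over generators of the extreme rays of $\sigma$. Add these functions to our family, for all such cells $\sigma$. There are $O(m)$ of them.

Finally, let $y\ne0$ be nonnegative on $S$, and let $\sigma$ be a cell containing it. All coefficients in $E_\sigma(y)$ are then nonnegative. So $y|_S=E_\sigma(y)+R_\sigma(y)$ is a nonnegative combination of our generators. Hence
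$$\operatorname{gen}(S)\le mK^{3h/4}+O(m)=O(|S|K^{-h/4})=O(|S|n^{-c}),\qquad c=\frac{\log K}{4\log(K^{2D}/\kappa)}.\qquad∎$$

## 5. What remains open

We have not optimised the constant $C$ in Theorem 1, and our lower bound exceeds $\sqrt n$ only in a very large fixed dimension. In particular, we do not decide whether $X_2(n)=O(\sqrt n)$. The constant $c_d$ comes from Ramsey's theorem and is far smaller than $1/\sqrt d$. The rate at which the optimal exponent tends to $1$ remains undetermined.

## References

[BBCR] B. Barak, M. Braverman, X. Chen, A. Rao, How to compress interactive communication, *SIAM J. Comput.* 42 (2013).

[BBZ] S. Bhore, R. Browne, D. W. Zheng, Strong lower bounds for weak epsilon-nets, arXiv:2610.40982.

[BFPS] G. Braun, S. Fiorini, S. Pokutta, D. Steurer, Approximation limits of linear programs (beyond hierarchies), *Math. Oper. Res.* 40 (2015).

[BHKL] A. E. Black, C. Hertrich, S. Kober, G. Loho, Two linear programs are better than one, arXiv:2610.15909.

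[BN] A. Ben-Tal, A. Nemirovski, On polyhedral approximations of the second-order cone, *Math. Oper. Res.* 26 (2001).

[F] H. Fawzi, On polyhedral approximations of the positive semidefinite cone, arXiv:1811.09649.

[FRT] S. Fiorini, T. Rothvoß, H. R. Tiwary, Extended formulations for polygons, *Discrete Comput. Geom.* 48 (2012).

[KSZ] M. Kwan, L. Sauermann, Y. Zhao, Extension complexity of low-dimensional polytopes, *Trans. Amer. Math. Soc.* 375 (2022); arXiv:2006.08836.

[Pa] A. Padrol, Extension complexity of polytopes with few vertices or facets, *SIAM J. Discrete Math.* 30 (2016).

[Po] A. Pór, Universality of vector sequences and universality of Tverberg partitions, arXiv:1805.07197.

[Ra] A. A. Razborov, On the distributional complexity of disjointness, *Theoret. Comput. Sci.* 106 (1992).

[Ro] T. Rothvoß, The matching polytope has exponential extension complexity, *J. ACM* 64 (2017).

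[S] Y. Shitov, Sublinear extensions of polygons, arXiv:1412.0728.

[Y] M. Yannakakis, Expressing combinatorial optimization problems by linear programs, *J. Comput. System Sci.* 43 (1991).
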